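# From Navier–Stokes–Fourier to BV solutions of the full Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every small BV entropy solution of the one-dimensional full Euler system is the vanishing dissipation limit of the Navier–Stokes–Fourier system, for all times. The gas is ideal and polytropic, with constant viscosity and heat conductivity. The Euler solution may contain infinitely many interacting shocks, rarefactions and contact discontinuities. The viscous initial data need only converge in relative energy, and no a priori bound on the viscous solutions is assumed.

## 1. Introduction

In the mass coordinate $m\in\mathbb R$, planar flows of a viscous, heat-conducting ideal gas satisfy

$$v_t=u_m,\qquad u_t+p_m=\nu\Big(\frac{\mu u_m}{v}\Big)_m,\qquad E_t+(pu)_m=\nu\Big(\frac{\mu uu_m+\kappa\theta_m}{v}\Big)_m. \tag{1.1}$$

Here $U=(v,u,\theta)$ consists of the specific volume, velocity and temperature, and

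$$p=\theta/v,\qquad E=c_v\theta+u^2/2,\qquad s=c_v\log\theta+\log v,\qquad c_v=1/(\gamma-1).$$

The constants $\gamma>1$ and $\mu,\kappa>0$ are arbitrary. For $\nu=0$, (1.1) is the full Euler system, with entropy condition $s_t\ge0$. By a choice of units and frame, the far-field state is $U_*=(1,0,1)$. The relative energy is

$$\eta(U|\bar U)=\tfrac12(u-\bar u)^2+c_v\bar\theta\,\Phi(\theta/\bar\theta)+\bar\theta\,\Phi(v/\bar v),\qquad \Phi(z)=z-1-\log z .$$

We use two known well-posedness results.

**(K)** Let $\nu>0$. Data with $U_0-U_*\in H^1$ and $v_0,\theta_0>0$ generate a unique global strong solution, with $v,\theta$ bounded above and away from zero on bounded time intervals [18]. Higher regularity propagates. We call the data and solution *smooth* if $U_0-U_*\in H^j$ for all $j$.

**(B)** The Euler system has an $L^1$-Lipschitz semigroup of entropy solutions, whose domain contains all functions in $U_*+L^1$ of sufficiently small total variation [3]. Every $L^1$-continuous entropy weak solution with values in this domain is a semigroup trajectory [4]. We call these trajectories *small BV solutions*.

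**Theorem 1.** *There is $\delta_1=\delta_1(\gamma,\mu,\kappa)>0$ with the following property. Let $U_0\in U_*+L^1(\mathbb R)$ have total variation at most $\delta_1$, and let $U$ be the small BV solution with datum $U_0$. Let $U^\nu$ be the solutions of (1.1) with any smooth data such that $\int\eta(U_0^\nu|U_0)\,dm\to0$ as $\nu\to0$. Then for every $T>0$,*

$$\lim_{\nu\to0}\ \sup_{0\le t\le T}\int_{\mathbb R}\eta\big(U^\nu(t,m)\,\big|\,U(t,m)\big)\,dm=0 .$$

Mollifications of $U_0$ at any vanishing scale are admissible data. So are data with unbounded total variation, density or temperature as $\nu\to0$. Thus vanishing physical dissipation selects the small BV solution, and the selection is stable in relative energy.

### Previous results

Feireisl [11] argues that the physically relevant Euler solutions should be identified as vanishing dissipation limits of the Navier–Stokes–Fourier system. He proves convergence in relative energy in three dimensions, with additional damping and radiation terms, as long as the Euler solution is smooth. After shocks form, the best results known to me are the following.

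- Bianchini and Bressan [2] proved convergence to small BV solutions for *artificial* viscosity, that is, a Laplacian on every conserved quantity.
- For *barotropic* flow, Chen and Perepelitsa [8] obtained subsequential limits by compensated compactness. Chen, Kang and Vasseur [5] proved convergence to small BV solutions, for viscosities growing at large density.
- For the heat-conducting system, convergence was known for special wave patterns. These include piecewise smooth flows with shocks [20], certain Riemann solutions [12, 13], and contact or entropy waves [10, 17].
- With arbitrary perturbations of finite relative energy, even a single weak shock had been treated only for Brenner's modified system, which adds diffusion to the mass equation (Eo, Eun and Kang [9]). That paper names the small BV problem as the goal.

To my knowledge, Theorem 1 is the first convergence theorem for general small BV solutions of the full Euler system under physical dissipation. It is one-dimensional, keeps the Prandtl number fixed, and gives neither a rate nor a uniform BV bound on $U^\nu$.

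### Method

We follow the strategy of Chen, Krupa and Vasseur [6] and of [5]: use front tracking with shifted shocks to show that $U^\nu$ stays close to the *set* of small BV functions. See [7] for the inviscid non-isentropic theory. Weights and shifts for shocks, and the nonlinear Poincaré inequality used with them, are due to Kang and Vasseur [15, 16].

There are two new tools.

1. An interaction functional, in the spirit of Bony's functional in kinetic theory, shows that the conductive entropy flux vanishes in the limit (Lemma 2.2). This handles contacts and rarefactions without a lower bound on the temperature.
2. A one-sided truncation, related to Riesz's rising sun lemma and to Lipschitz truncation, moves each infinitesimal piece of a shock layer out of regions where the solution is large (Lemma 3.1). This replaces the missing bounds on the energy flux and the missing diffusion of $v$. It also gives local energy conservation in the limit.

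## 2. A priori estimates

Put

$$\sigma=\frac{\mu\nu u_m}{v}-p,\qquad J=\frac{\kappa\nu\theta_m}{v\theta},\qquad d=d_1+d_2=\frac{\mu\nu u_m^2}{v\theta}+\frac{\kappa\nu\theta_m^2}{v\theta^2}.$$

Then

$$u_t=\sigma_m,\qquad c_v\theta_t=\sigma u_m+(\theta J)_m,\qquad s_t=J_m+d. \tag{2.1}$$

For a constant state $\bar U$ we have $\eta(U|\bar U)=E-\bar uu+\bar pv-\bar\theta s+\text{const}$. Hence

$$\eta_t+\mathcal F_m=-\bar\theta d,\qquad \mathcal F=q-\frac{\nu n_m}{v}=-(\sigma u+\theta J)+\bar u\sigma-\bar pu+\bar\theta J+\bar p\bar u, \tag{2.2}$$

where

$$q=(p-\bar p)(u-\bar u),\qquad n=\tfrac\mu2(u-\bar u)^2+\kappa\bar\theta\,\Phi(\theta/\bar\theta).$$

Write $\eta_*=\eta(U|U_*)$. We have $|v-1|+|u|+|\theta-1|+|s|\le C(\sqrt{\eta_*}+\eta_*)$, and similarly at nearby reference states. Consequently, for all $U$ and all $\bar U,\bar U'$ near $U_*$,

$$\eta(U|\bar U)\le2\eta(U|\bar U')+C|\bar U-\bar U'|^2. \tag{2.3}$$

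The *reflection* $(m,u)\mapsto(-m,-u)$ preserves (1.1), reverses $\mathcal F$ and $q$, and exchanges 1-waves with 3-waves.

In the rest of this section $U=U^\nu$ is as in Theorem 1, $\nu$ is small, and constants may depend on $T$ and $U_0$. Integrating (2.2) gives

$$\sup_t\int\eta_*\,dm+\int_0^T\!\!\int d\,dm\,dt\le C. \tag{2.4}$$

**Lemma 2.1.** *Uniformly in $t\le T$ and $m_0\in\mathbb R$,*

$$\Big|\int_0^t\sigma(t',m_0)\,dt'\Big|+\Big|\int_0^tu(t',m_0)\,dt'\Big|+\int_0^T\!\!\int_{m_0}^{m_0+1}p\,dm\,dt\le C .$$

*Proof.* Let $\Sigma=\int_0^t\sigma\,dt'$. Since $\Sigma_m=u-u(0)$, the oscillation of $\Sigma$ on unit intervals is bounded. For a fixed bump function $\varphi\ge0$ translated to $m_0$,

$$\frac{d}{dt}\int\varphi\Sigma v=-\int\big(\mu\nu\varphi'u+\varphi\theta+\varphi u(u-u(0))+\varphi'\Sigma u\big).$$

By (2.4) and Jensen's inequality, $c\le\int\varphi v\le C$. So $|\Sigma(t,m_0)|\le C+C\int_0^t|\Sigma(t',m_0)|\,dt'$, and Gronwall's lemma applies.

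The function $\int_0^tu\,dt'$ and its derivative $v-v(0)$ are bounded in $L^1$ on unit intervals, which gives the second bound. The third follows from $\int_0^Tp\,dt=\mu\nu\log(v(T)/v(0))-\Sigma(T)$. ∎

Call a family $f^\nu$ *negligible* if, for every $\varphi\in C^1_c(\mathbb R)$,

$$\int_{t_1}^{t_2}\!\!\int\varphi(m-m_0-\lambda t)f^\nu\,dm\,dt\to0$$

uniformly in $0\le t_1\le t_2\le T$, $m_0\in\mathbb R$ and bounded $\lambda$. Since $(\sigma+p)^2=\mu\nu p\,d_1$, the viscous stress $\sigma+p$ is negligible.

**Lemma 2.2.** *The entropy flux $J$ is negligible.*

*Proof.* By (2.4), $M_\nu:=\sup_t|\{\theta<\sqrt\nu\}|\le C/|\log\nu|$.

**Step 1: an interaction functional.** Let $z=(1-\theta/\sqrt\nu)_+$. In this step primes denote values at a second point $m'$. Set

$$\Theta=\theta+\theta'+\nu^2,\qquad K(w,\theta,\theta')=\frac{\nu w}{\Theta+w^2}\,\frac{z^2z'^2}{z^2+z'^2},\qquad \mathcal I(t)=\iint_{m<m'}K(u-u',\theta,\theta')\,dm\,dm'.$$

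The kernel is $C^{1,1}$ and is supported where $\theta,\theta'\le\sqrt\nu$. There $\Theta\le3\sqrt\nu$, so

$$|K|\le1,\quad |K_{ww}|+|K_\theta|\le C\nu z\Theta^{-3/2},\quad |K_{w\theta}|\le C\nu z\Theta^{-2},\quad |K_{\theta\theta}|\le C\nu\Theta^{-5/2}.$$

By antisymmetry,

$$\dot{\mathcal I}=\iint\operatorname{sgn}(m'-m)\,(K_wu_t+K_\theta\theta_t)\,dm\,dm'.$$

Insert (2.1) and integrate by parts in $m$. Since $K_\theta=0$ at $w=0$, the diagonal contributes $\int b\sigma\,dm$, where

$$b(\theta)=2K_w(0,\theta,\theta)=\frac{\nu z^2}{2\theta+\nu^2},\qquad 0\le\nu b\le1 .$$

Up to sign, the remaining integrand is

$$\sigma(K_{ww}u_m+K_{w\theta}\theta_m)-c_v^{-1}K_\theta\sigma u_m+c_v^{-1}\theta J(K_{w\theta}u_m+K_{\theta\theta}\theta_m).$$

We have

$$u_m^2+\theta_m^2/\theta\le C\theta^2d/(\nu p),\qquad |\theta Ju_m|\le C\theta^{3/2}d,\qquad \theta J\theta_m=\theta^2d_2.$$

So this integrand is at most $C\sqrt{b\sigma^2/p}\,\sqrt d+Cd$ in absolute value. It vanishes unless $\theta'<\sqrt\nu$. With $Z=\int_0^T\!\int b\sigma^2/p$, we obtain

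$$\Big|\int_0^t\!\!\int b\sigma\Big|\le CM_\nu(1+\sqrt Z)\qquad(t\le T). \tag{2.5}$$

**Step 2: renormalization.** Let $g(\theta)=\mu\nu\int_\theta^\infty b(r)r^{-1}dr$. Then $0\le g\le\mu\log_+(\sqrt\nu/\theta)$. Since $b$ is nonincreasing, $\theta^2g''\ge\mu\nu b$. Using $\mu\nu u_m=v(\sigma+p)$ in (2.1) gives

$$c_vg_t+\mu(\nu bJ)_m+b\sigma^2/p+\theta^2g''d_2=-b\sigma. \tag{2.6}$$

Initially, $\int g\le C\int\eta(U^\nu_0|U_0)\to0$. Integrating (2.6) and using (2.5),

$$\sup_t\int g+Z+\iint\theta^2g''d_2\to0. \tag{2.7}$$

From $p^2\le2\sigma^2+2(\sigma+p)^2$ we also get

$$bp\le2b\sigma^2/p+2\mu\nu b\,d_1. \tag{2.8}$$

Thus $\iint bp\le C$ and $\iint b|\sigma|\le C\sqrt Z\to0$. Integrating (2.6) over $[0,t]\times(-\infty,m]$ now shows that $\int_0^t\nu bJ\,dt'\to0$ uniformly. After an integration by parts in time, $\nu bJ$ is negligible.

**Step 3: the remainder.** Recall that $J^2=\kappa\nu p\,d_2/\theta$. Where $\theta\ge\sqrt\nu/2$, we have $|J|\le C\nu^{1/4}\sqrt{pd}$, which is negligible by Lemma 2.1. Elsewhere $z\ge\frac12$ and $1-\nu b\le C\theta/(2\theta+\nu^2)$. There (2.8) gives

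$$(1-\nu b)|J|\le C\sqrt{bp\,d_2}\le C\sqrt{b\sigma^2/p}\,\sqrt{d_2}+C\sqrt{\nu b\,d_2}\,\sqrt{d_1},$$

which tends to zero in $L^1$ by (2.7). ∎

## 3. A one-sided truncation

In this section $\nu=1$. Let $k$ be a large constant and put

$$\Lambda=k^5 .$$

In Sections 3 and 4, constants $C,c>0$ depend only on $\gamma,\mu,\kappa$, while $C_k$ may also depend on $k$. Consider

$$H=\Lambda\eta(U|\hat U)-h_0,\qquad |\hat U-U_*|+|h_0|\le C/\Lambda,\qquad \tilde H=H-k^2|v-1| .$$

By (2.3) and Young's inequality,

$$\tfrac\Lambda2\eta_*-\tfrac C\Lambda\le H\le2\Lambda\eta_*+\tfrac C\Lambda,\qquad f:=\frac{\tilde H}{v}+\frac Ck\ge\frac\Lambda8\,\frac{\eta_*}{v}. \tag{3.1}$$

For the last inequality, note that $\tilde H\ge\frac\Lambda4\eta_*-C/k$, and that $\eta_*\ge c$ when $v\le\frac12$.

Let $U$ be a smooth solution. We also allow $U$ to be replaced on a half-line $m\ge L$ by a constant within $1/\Lambda$ of $U_*$. At a fixed time, define for $z>\xi$

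$$r=\frac{z-\xi}{1+z-\xi},\qquad x(m)=\frac1r\int_z^mv,\qquad \Gamma(\xi,z)=\int_\xi^z(H-k)\,dm+\int_z^\infty(1-x)_+^2\,\tilde H\,dm .$$

Put $\Gamma(\xi,\xi)=0$ and

$$\Gamma(\xi)=\max_{z\ge\xi}\Gamma(\xi,z)\ge0 .$$

The maximum exists because $H\le k/2$ near $+\infty$. The function $\Gamma(\xi)$ is locally Lipschitz in $(t,\xi)$, with a constant depending on the solution. We call $\xi$ *resting* if $\Gamma(\xi)=0$, and *displaced* otherwise.

Below, $\partial^+$ denotes a lower right Dini derivative and $M$ is the Hardy–Littlewood maximal operator.

**Lemma 3.1.** *Let $z$ be a maximizer for $\xi$.*

**(a)** *For all $\ell>0$, $\int_z^{z+\ell}|v-1|\le3\ell/k$. In particular, if $z>\xi$, then $I:=\{0\le x\le1\}\subset[z,z+2r]$.*

**(b)** *If $\xi$ is resting, then $|U(\xi)-U_*|\le Ck^{-2}$, $\partial_\xi^+\Gamma\ge0$ and $\partial_t^+\Gamma\ge0$.*

**(c)** *If $\xi$ is displaced, then $H(U(\xi))+\partial_\xi^+\Gamma\ge k/3$.*

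**(d)** *Suppose $\xi$ is displaced and $U$ solves (1.1) on $[\xi,z+2]$. Let $d_\xi=d\,1_{[\xi,z+2]}$. There is $m^*\in I$ with $|U(m^*)-U_*|\le Ck^{-2}$ such that*

$$\partial_t^+\Gamma(\xi)\ge\Lambda\mathcal F(U|\hat U)(\xi)-\mathrm{Err},\qquad \mathrm{Err}=2+Ck^3|u(m^*)|+C_k\Big(\sqrt{Md_\xi(\xi)}+\int d_\xi\Big).$$

Part (d) says that $\partial_t\Gamma$ cancels the uncontrolled flux at a displaced point, up to an error at most linear in the entropy production.

*Proof.* Write $\langle F\rangle=\int_0^12(1-x)F\,dx$ and $r'=\partial_zr\in(0,1]$. For any $z>\xi$,

$$\begin{aligned}\partial_z\Gamma(\xi,z)&=k^2|v(z)-1|-k+\big\langle(v(z)+r'x)\tilde H/v\big\rangle\\&\ge\tfrac{k^2}2|v(z)-1|-k-1+\big\langle(v(z)+r'x)f\big\rangle.\end{aligned} \tag{3.2}$$

Integrating from a maximizer gives (a).

By (3.1), the second integral in $\Gamma(\xi,z)$ is at least $-Cr/k$. At a resting point, letting $z\downarrow\xi$ therefore gives $H(U(\xi))\le k+1$. Together with $\Gamma\ge0$, this proves (b).

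Now let $\xi$ be displaced. Then (3.2) is nonpositive at the maximizer, and $v(z)\ge1-3/k$. Hence $\langle f\rangle\le2k$ and $r'\langle xf\rangle\le(k+1)/(2-3/k)\le2k/3$. Since

$$H(U(\xi))+\partial_\xi\Gamma(\xi,z)=k-r'\langle x\tilde H/v\rangle,$$

we obtain (c). Using $|p-1|\le C(\sqrt{\eta_*/v}+\eta_*/v)$, we also obtain

$$\langle\eta_*/v\rangle\le16k^{-4},\qquad\langle|\tilde H|/v\rangle\le3k,\qquad\langle|p-\hat p|\rangle\le Ck^{-2}. \tag{3.3}$$

Let $m^*$ be the first point of $I$ with $\eta_*/v\le16k^{-4}$.

To prove (d), differentiate $\Gamma(\xi,z)$ in time with $\xi,z$ fixed. Use (2.2), $x_t=(u-u(z))/r$, and

$$-\langle\mathcal F\rangle=-\langle q\rangle+\frac2r\Big(\int_0^1n\,dx-n(z)\Big).$$

With $V=\int_I|u_m|\,dm$, the bounds (3.3) give

$$\partial_t^+\Gamma\ge\Lambda\mathcal F(\xi)-1-Ck^3|u(m^*)|-C_k\!\int d_\xi+\Big[\frac{2\Lambda}r\Big(\int_0^1n\,dx-n(z)\Big)-C_kV\Big]. \tag{3.4}$$

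Set $D=\int_Id\,dm$ and

$$j=rD=\int_0^1\big(\mu u_x^2/\theta+\kappa(\log\theta)_x^2\big)\,dx .$$

If $j\le1$, then $\log\theta$, $u$ and $n$ are bounded on $I$, by comparison with $m^*$, and their variation is at most $C\sqrt j$. The bracket in (3.4) is then at least $-C_k\sqrt j/r=-C_k\sqrt{D/r}$.

If $j>1$, consider the subinterval $0\le x\le1/(2j)$. By (a), its length in $m$ is at least $r/(4j)$. By (3.3), $\int\eta_*\,dm\le r$ on it. It therefore contains a point with $\eta_*\le4j$. On this subinterval $\log\theta$ varies by at most $C$, and hence $u$ varies by at most $C\sqrt j$. Thus $n(z)\le Cj$. Moreover, since $\theta\le C(1+n)$,

$$C_kV\le C_k\Big(j\int_0^1\theta\,dx\Big)^{1/2}\le\Lambda\int_0^1n\,dx+C_kj .$$

So the bracket is at least $-C_kD$.

Finally, $I\subset[\xi,\xi+3(z-\xi)]$, so $D/r=D+D/(z-\xi)\le D+3Md_\xi(\xi)$. This proves (d). ∎

We will use Kolmogorov's inequality, a consequence of the weak $(1,1)$ bound for $M$. For a bounded weight $\rho\ge0$,

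$$\int_A\sqrt{MF}\,\rho\,dm\le C\Big(\|\rho\|_\infty\|F\|_{L^1}\int_A\rho\,dm\Big)^{1/2}. \tag{3.5}$$

## 4. A weak shock under arbitrary perturbations

The next lemma is a version of the nonlinear Poincaré inequality of [16]. We give a short proof.

**Lemma 4.1.** *There is an absolute $c_0>0$ such that every Lipschitz $W$ on $[0,1]$ with $\int W^2\le C_1$ satisfies*

$$\int_0^1\Big(W^2+\tfrac23W^3+c_0(W^2+|W|^3)\Big)dy\le\frac45\int_0^1y(1-y)W_y^2\,dy+C(C_1)A^2,$$

*where $A=\int_0^1(W^2+2W)\,dy$.*

*Proof.* Let $f=1+W$, so that $\int f^2=1+A$, and let $D=\int y(1-y)f_y^2$. The sharp Sobolev inequality on the sphere $S^2$ [1], applied to zonal functions, reads

$$\|f\|_j^2\le\|f\|_2^2+\tfrac{j-2}2D,\qquad 2\le j<\infty .$$

Put

$$\Pi(f)=\tfrac23f^3-f^2+\tfrac13=\tfrac13(f-1)^2(2f+1)=W^2+\tfrac23W^3.$$

The case $j=4$ gives $\int|f|^3\le\|f\|_2\|f\|_4^2\le\sqrt{1+A}\,(1+A+D)$. If $A\le\frac14$, it follows that

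$$\int\Pi(|f|)\le\Pi(\sqrt{1+A})+\tfrac23\sqrt{1+A}\,D\le CA^2+\tfrac34D .$$

If $A>\frac14$, the case $j=6$ gives $\int|f|^3\le C(1+D)^{3/4}$, and the same final bound holds.

Pointwise, $\Pi(f)=\Pi(|f|)-\frac43f_-^3$ and $W^2+|W|^3\le C(\Pi(|f|)+f_-^3)$. So for small $c_0$ the integrand on the left is at most $\frac{16}{15}\Pi(|f|)$. ∎

**Proposition 4.2.** *One can fix $k$ large, and then $\delta_0\in(0,1/\Lambda]$ small, so that the following holds. Let $(U_L,U_R)$ be an entropic 3-shock with both states within $\delta_0$ of $U_*$. Put $\varepsilon=u_L-u_R>0$, $a_L=1$ and $a_R=e^{\Lambda\varepsilon}$. For each $\tau\in(0,1/\Lambda]$ there is $C'$, depending on the shock and on $\tau$, with this property.*

*Let $h\ge C'\nu$, $t_0\ge0$ and $m_0\in\mathbb R$. For any smooth solution of (1.1), set*

$$\mathcal E(t,X)=\int_{m_0}^Xa_L\eta_L\,dm+\int_X^{m_0+h}a_R\eta_R\,dm+\int_{t_0}^t\big(a_R\mathcal F_R(m_0+h)-a_L\mathcal F_L(m_0)\big)dt',$$

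*where subscripts indicate the reference state. Then there are an exit time $t_1\in[t_0,\infty]$ and points $X(t)\in[m_0,m_0+h]$ such that, for all finite $t\in[t_0,t_1]$,*

$$\mathcal E(t,X(t))+\tau\varepsilon\,(X(t)-m_0)\le\mathcal E(t_0,m_0)+\tau(t-t_0)+C'\nu .$$

*If $t_1<\infty$, then $X(t_1)\ge m_0+h/2$.*

The corresponding statement for 1-shocks follows by reflection.

*Proof.* Rescale and translate so that $\nu=1$, $t_0=m_0=0$, and the box is $[0,L]$ with $L=h/\nu$. Let $\lambda>1$ be the shock speed, and put

$$c_*=\sqrt\gamma,\qquad B=\mu+\kappa(\gamma-1)^2/\gamma.$$

**Step 0: the viscous profile.** Parametrize the travelling wave as $\tilde U(y)$, $y\in[0,1]$, with $\tilde u=u_L-\varepsilon y$ and $dy/dm=g(y)$. Then

$$\begin{gathered}\tilde U_y=\varepsilon\Big[\Big(\frac1{c_*},-1,-\frac{\gamma-1}{c_*}\Big)+O(\delta_0)\Big],\qquad |\tilde U_{yy}|+|g_y|\le C\varepsilon,\\ g=\varepsilon\Big(\frac{\gamma+1}{2B}+O(\delta_0)\Big)y(1-y).\end{gathered} \tag{4.1}$$

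This follows from the standard center manifold construction (cf. [19]), which we recall. The integrated profile equations form a planar system depending smoothly on $(U_R,\lambda)$. At $(U_*,c_*)$ they read

$$v=1-u/c_*,\qquad \mu u'=\theta-v(1+c_*u),\qquad \kappa\theta'/v=u+\tfrac{c_*}2u^2-c_*c_v(\theta-1).$$

The linearization has one negative eigenvalue and the null direction $\theta-1=(\gamma-1)u/c_*$. Also,

$$\mu u'+\tfrac{\gamma-1}{c_*}\,\kappa\theta'/v=\tfrac{\gamma+1}2u^2 .$$

On the parameter-dependent center manifold we therefore have $u'=F(u)$, with $F''=(\gamma+1)/B+O(\delta_0)$ and $F(u_L)=F(u_R)=0$. This gives (4.1).

With $T_1=\mu g\tilde u_y/\tilde v$ and $T_2=\kappa g\tilde\theta_y/\tilde v$, the profile equations are

$$\lambda\tilde v_y=-\tilde u_y,\qquad\lambda\tilde u_y-\tilde p_y=-T_{1,y},\qquad\lambda c_v\tilde\theta_y-\tilde p\tilde u_y=-T_{2,y}-T_1\tilde u_y. \tag{4.2}$$

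To obtain a layer of finite width, take $0<\iota\le\varepsilon$ and solve

$$y'=g(y)+\iota,\qquad y(0)=\tfrac12 .$$

The solution reaches $0$ and $1$ within distance $R=1/\iota$, and we extend it by these constants. We have $y'\le C\varepsilon$. The inverse function $\xi_y$ satisfies $|\xi_y|\le C\varepsilon^{-1}|\log(y(1-y))|$. We assume $L\ge8R$.

**Step 1: the functional.** Put $a(y)=e^{\Lambda\varepsilon y}$ and

$$H_y(U)=(\varepsilon a)^{-1}\partial_y\big[a\,\eta(U|\tilde U(y))\big].$$

Here and below, $\partial_y$ acts only on the weight and the reference state. The function $H_y$ has the form required in Section 3, with

$$(\hat u,\hat p,\hat\theta)=\big(1+(\Lambda\varepsilon)^{-1}\partial_y\big)(\tilde u,\tilde p,\tilde\theta),\qquad h_0=\Lambda\eta(\tilde U|\hat U).$$

Likewise, $(\varepsilon a)^{-1}\partial_y(a\mathcal F)=\Lambda\mathcal F(U|\hat U)+O(1/\Lambda)$.

Replace $U$ by $U_R$ on $m\ge L$, and let $\Gamma_y$ be the truncation associated with $H_y$. For $X\ge R$, put $m_y=X+\xi_y$ and

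$$\begin{aligned}G(t,X)={}&\int_0^\infty a\,\eta(U|\tilde U)\big|_{y=y(m-X)}\,dm-\varepsilon\int_0^1\Gamma_y(t,m_y)\,a\,dy\\&+\int_0^t\big(a_R\mathcal F_R(L-)-a_L\mathcal F_L(0)\big)dt'+\tau\varepsilon X .\end{aligned}$$

This function is continuous. For $X>L+R$ all $\Gamma_y(m_y)$ vanish, so $G\to\infty$ as $X\to\infty$. Let $t_1$ be the first time at which $G(t,\cdot)$ has a minimizer $X\ge L/2$. We will prove that

$$\text{the upper right derivative }\dot G\text{ of }G(\cdot,X)\text{ is at most }\tau\text{ at any minimizer }X<L/2. \tag{4.3}$$

**Step 2: consequences of minimality.** Fix such $t$ and $X$, and identify each label $y$ with the point $m_y$. Let $\mathcal R$ be the closed set of labels with $\Gamma_y(m_y)=0$, and let $\mathcal S=[0,1]\setminus\mathcal R$. The measure $|\cdot|$ refers to $dy$, and $\|\cdot\|$ is the norm of $L^2(\mathcal R,dy)$.

Let $\Psi_y(\xi)=\int_0^\xi H_y\,dm+\Gamma_y(\xi)$. Minimality gives

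$$\int_0^1\big(\Psi_y(m_y+\ell)-\Psi_y(m_y)\big)a\,dy\le\tau\ell\qquad(\ell>0). \tag{4.4}$$

By Lemma 3.1(b),(c), each increment is at least $-C\ell/\Lambda$. Letting $\ell\downarrow0$ and using Fatou's lemma,

$$Y:=\int_{\mathcal R}H_y\,a\,dy+\frac k3\int_{\mathcal S}a\,dy\le\tau .$$

With (3.1), this gives

$$|Y|\le C/\Lambda,\qquad|\mathcal S|\le Ck^{-6},\qquad\|U-U_*\|\le C/\Lambda. \tag{4.5}$$

The resting labels in $[\frac14,\frac12]$ have measure at least $\frac18$ and lie in $[X-C/\varepsilon,X]$. Their increments in (4.4) are at least $\int_{m_y}^{m_y+\ell}H_y$. Applying (4.4) with $\ell+C/\varepsilon$ in place of $\ell$, we get

$$\Lambda\int_X^{X+\ell}\eta_*\,dm\le C(\ell+1/\varepsilon)/\Lambda\qquad(\ell>0).$$

Let $z_y$ be the smallest maximizer for the label $y$, and let $z'=\max(m_y,X)$. If $z_y>z'$, comparison with $z'$ gives

$$k(z_y-z')\le\int_X^{z_y+2}(H_y)_+\,dm+\frac Ck\le\frac C\Lambda\Big(z_y-X+\frac1\varepsilon\Big)+\frac Ck .$$

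In all cases, therefore,

$$|z_y-X|\le2|\xi_y|+1/\varepsilon,\qquad z_y+2\le X+4R<L. \tag{4.6}$$

So Lemma 3.1(d) applies to every displaced label. Differentiate $G$ using (2.2), Lemma 3.1 and Fatou's lemma, and subtract $\lambda\varepsilon Y$. This gives

$$\dot G-\lambda\varepsilon Y\le\mathcal P+\varepsilon\int_{\mathcal S}\Big(\mathrm{Err}+1-\frac k3\Big)a\,dy, \tag{4.7}$$

where

$$\mathcal P=\int_{\mathcal R}\partial_y(a\mathcal F-\lambda a\eta)\,dy-\int_0^La\tilde\theta d\,dm .$$

**Step 3: displaced labels.** Define

$$w=u-\tilde u,\qquad\vartheta=\log(\theta/\tilde\theta),\qquad\beta=\log(v/\tilde v),\qquad Z=(w,\vartheta,\beta).$$

Then $|Z|\le Ck^{-2}$ on $\mathcal R$, and $\|Z\|\le C/\Lambda$. Primes now denote $m$-derivatives. Let

$$\mathsf d=\mu w'^2+\kappa\vartheta'^2\ \text{ on }\mathcal R,\qquad \mathsf d=d\ \text{ on }[0,L]\setminus\mathcal R,\qquad\mathcal D=\int_0^L\mathsf d\,dm .$$

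Note that $d\le C\mathsf d+C(\varepsilon y')^21_{\mathcal R}$ on $[0,L]$.

Suppose $U$ is within $Ck^{-2}$ of $U_*$ at two points $m_1<m_2$. Then the increments between them satisfy

$$\big(\mu[u]^2+\kappa[\log\theta]^2\big)^{1/2}\le(1+1/k)\int_{m_1}^{m_2}\sqrt{vd}\,dm. \tag{4.8}$$

Indeed, $vd=\mu u_m^2/\theta+\kappa(\log\theta)_m^2$, so (4.8) is immediate if $|\log\theta|\le1/k$ throughout. Otherwise its right side is at least $c/k$, which exceeds the left side.

We claim that

$$\varepsilon\int_{\mathcal S}(\mathrm{Err}+1)\,a\,dy\le\frac k4\varepsilon|\mathcal S|+\frac1{20}\mathcal D. \tag{4.9}$$

Apply (3.5) with $\rho=y'\le C\varepsilon$. The terms of Err that involve $d$ contribute at most

$$C_k\varepsilon\big(\varepsilon^2|\mathcal S|+\sqrt{\varepsilon|\mathcal S|\mathcal D}+\mathcal D\big)\le C_k\varepsilon\,(\varepsilon|\mathcal S|+\mathcal D).$$

The term $Ck^3|u(m^*)|$ is always at most $Ck$. Let $\alpha$ be the measure of the set of labels where it exceeds $k/10$, and suppose $\alpha>0$. One of these labels has $|\xi_y|\le C\varepsilon^{-1}\log(1/\alpha)$, and for it $|u(m^*)|\ge ck^{-2}$. By (4.5), there is a resting point $m^\circ$ within $C/\varepsilon$ of $X$ with $|u(m^\circ)|\le C/\Lambda$.

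By (4.6), and Lemma 3.1(a) applied at the smaller of $z_y$ and $m^\circ$, the integral of $v$ between $m^\circ$ and $m^*$ is at most $C\varepsilon^{-1}\log(1/\alpha)$. Hence (4.8) gives

$$ck^{-2}\le C\varepsilon+C\big(\mathcal D\,\varepsilon^{-1}\log(1/\alpha)\big)^{1/2}.$$

Since $\alpha\le Ck^{-6}$, we conclude that

$$\varepsilon k\alpha\le Ck^5\alpha\log(1/\alpha)\,\mathcal D\le Ck^{-1}(\log k)\,\mathcal D.$$

This proves (4.9) for $k$ large and $\delta_0$ small.

**Step 4: resting labels.** Redefine $w,\vartheta$ on $\mathcal S$ by linear interpolation in $m$, and by constants on end components. On an interior component $(m_1,m_2)$, use (4.8) and $\int_{m_1}^{m_2}v\le(1+3/k)(m_2-m_1)$. The increments of the profile there are $O(\varepsilon[y])$. Summing over the components,

$$\int_{\rm layer}(\mu w'^2+\kappa\vartheta'^2)\,dm\le(1+C/k)\mathcal D+C_k\varepsilon^3|\mathcal S|. \tag{4.10}$$

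Put $\pi=\vartheta-\beta$ and $\mathsf e(x)=e^x-1-x$. On $\mathcal R$ we have

$$\partial_yq=-\tilde p_yw-\tilde u_y(p-\tilde p),\qquad \partial_y\eta=-\tilde u_yw+\tilde p_y(v-\tilde v)-\tilde\theta_y(s-\tilde s). \tag{4.11}$$

Using (4.2), we obtain the exact identities

$$\partial_y(q-\lambda\eta)=-T_{1,y}w-T_{2,y}\vartheta-T_1\tilde u_y\vartheta-\tilde u_y\tilde p\,\mathsf e(\pi)-\lambda\tilde p_y\tilde v\,\mathsf e(\beta)$$

and

$$y'\partial_y(\mathcal F-q)-\tilde\theta d=\frac\mu v\Big[\tilde u'^2(1-e^{-\vartheta})+\tilde u'w'(1-2e^{-\vartheta})-e^{-\vartheta}w'^2\Big]-\frac\kappa v\big[\tilde\theta'\vartheta'+\tilde\theta\vartheta'^2\big].$$

Add to $\mathcal P$ the integral of $\big(a(T_1w+T_2\vartheta)\big)'$ over the layer. This integral is zero, because $T_1,T_2$ vanish at $y=0,1$. We have $|T_i|\le C\varepsilon y'$ and $|T_{i,y}|\le C\varepsilon^2$. By (4.10), the part over $\mathcal S$ is therefore at most $C_k(\varepsilon\mathcal D+\varepsilon^2|\mathcal S|)$.

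On $\mathcal R$, use $T_1=\mu\tilde u'/\tilde v+O(\varepsilon\iota)$ and $T_2=\kappa\tilde\theta'/\tilde v+O(\varepsilon\iota)$. Up to these errors, all terms linear in the perturbation cancel. This includes those in $a'(\mathcal F-q+T_1w+T_2\vartheta)$. The integrand with respect to $dm$, divided by $a$, becomes

$$\begin{aligned}&y'\big[\Lambda\varepsilon(q-\lambda\eta)-\tilde u_y\tilde p\,\mathsf e(\pi)-\lambda\tilde p_y\tilde v\,\mathsf e(\beta)\big]-\frac{\mu e^{-\vartheta}w'^2+\kappa\tilde\theta\vartheta'^2}{v}\\&\qquad+O_k\big(\varepsilon\mathsf d+\varepsilon^2y'|Z|^2+\iota y'\big).\end{aligned}$$

Freezing the coefficients by (4.1), we get

$$\mathcal P\le\varepsilon\int_{\mathcal R}P\,dy-(1-C/k)\mathcal D+C_k\varepsilon\delta_0\big(\|Z\|^2+|\mathcal S|\big)+C_k\iota, \tag{4.12}$$

where

$$P=\Lambda\Big[(e^\pi-1)w-c_*\big(\tfrac12w^2+c_v\mathsf e(\vartheta)+\mathsf e(\beta)\big)\Big]+\mathsf e(\pi)+\gamma\,\mathsf e(\beta).$$

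**Step 5: reduction to one variable.** Introduce the linear coordinates

$$\zeta=(\pi-c_*w,\ c_v\vartheta+\beta),\qquad\bar w=\frac1B\Big(\mu w+\kappa\frac{\gamma-1}{c_*}\vartheta\Big),$$

and put $W=\Lambda\bar w$. On the line $\zeta=0$ we have $\pi=c_*w$, $\beta=-w/c_*$, $\vartheta=(\gamma-1)w/c_*$ and $\bar w=w$.

The quadratic part of the bracket in $P$ is

$$-\frac{\zeta_1^2}{2c_*}-\frac{c_*\zeta_2^2}{2\gamma c_v}.$$

On $\zeta=0$, its cubic part is $\frac{\gamma+1}3w^3$, and the quadratic part of $\mathsf e(\pi)+\gamma\mathsf e(\beta)$ is $\frac{\gamma+1}2w^2$. Since $|Z|\le Ck^{-2}$, Young's inequality gives, on $\mathcal R$,

$$P\le\frac{\gamma+1}{2\Lambda^2}\Big(W^2+\tfrac23W^3+Ck^{-2}(W^2+|W|^3)\Big)-c\Lambda|\zeta|^2 .$$

By Cauchy–Schwarz, $\mu w'^2+\kappa\vartheta'^2\ge B\bar w'^2$. So (4.1) gives

$$\int_{\rm layer}(\mu w'^2+\kappa\vartheta'^2)\,dm\ge(1-C\delta_0)\,\varepsilon\,\frac{\gamma+1}{2\Lambda^2}\int_0^1y(1-y)W_y^2\,dy .$$

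On $\mathcal S$ we have $|W|\le Ck^3$. By (4.5), $\int_0^1W^2\le C$ with $C$ independent of $k$. Also $\Lambda^{-2}\int_{\mathcal S}(W^2+|W|^3)\le C|\mathcal S|$. Lemma 4.1 and (4.10) now yield

$$\varepsilon\int_{\mathcal R}P\,dy\le\Big(\frac45+\frac Ck\Big)\mathcal D-c\varepsilon\big(\Lambda\|\zeta\|^2+\|\bar w\|^2\big)+C\varepsilon|\mathcal S|+C\varepsilon(A/\Lambda)^2. \tag{4.13}$$

It remains to compare $A/\Lambda$ with $Y$. By (4.1) and (4.11), on $\mathcal R$,

$$aH_y=\Lambda\bar w^2+2\bar w+O\big(|\zeta|+\Lambda|\zeta||Z|+|Z|^2+\Lambda|Z|^3\big)+O_k(\delta_0|Z|).$$

Using $\|Z\|\le C/\Lambda$ and $|Z|\le Ck^{-2}$, we find

$$|A/\Lambda-Y|\le C\big(k|\mathcal S|+\|\zeta\|+k^{-2}\|\bar w\|\big).$$

Combine this with (4.7), (4.9), (4.12) and (4.13). The available negative terms are $\frac1{10}\mathcal D$, $\frac k{12}\varepsilon|\mathcal S|$ and $c\varepsilon(\Lambda\|\zeta\|^2+\|\bar w\|^2)$. For $k$ large and then $\delta_0$ small, they absorb all errors except those in $Y$ and $\iota$. Thus

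$$\dot G\le\varepsilon(\lambda Y+CY^2)+C_k\iota .$$

Since $Y\le\tau$ and $|Y|\le C/\Lambda$, the first term is at most $C\varepsilon\tau\le\tau/2$. Choosing $\iota$ small proves (4.3).

**Step 6: return to a sharp front.** By (4.3), for $t\le t_1$,

$$\min G(t,\cdot)\le G(0,R)+\tau t.$$

Since $H_y\ge-C$ and $\Gamma_y\ge0$, we have $G(0,R)\le\mathcal E(0,0)+CR$.

Let $X$ be a minimizer at time $t$, with $X\ge L/2$ if $t=t_1$. Put $X'=X+4R$. The bound $z_y+2\le X'$ in (4.6) used only minimality, so it still holds. It gives $\Gamma_y(m_y)\le\int_{m_y}^{X'}H_y\,dm+CR$. Moreover,

$$\int_0^\infty a\eta\,dm-\varepsilon\int_0^1\!\!\int_{m_y}^{X'}H_y\,dm\;a\,dy=\int_0^{X'}a_L\eta_L\,dm+\int_{X'}^\infty a_R\eta_R\,dm .$$

Replacing $X'$ by $X(t)=\min(X',L)$ does not increase the right side. Hence $\mathcal E(t,X(t))+\tau\varepsilon X(t)\le G(t,X)+CR$. Undoing the scaling proves the proposition with $C'=CR$. ∎

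From now on $k$, $\Lambda$ and $\delta_0$ are fixed, and constants may depend on them.

## 5. The viscous solution stays close to BV

**Proposition 5.1.** *There is $C_0$ such that the following holds for small $\delta_1$. Let $\mathcal B$ be the set of functions that equal $U_*$ outside a bounded set and have total variation at most $C_0\delta_1\le\delta_0/2$. In the setting of Theorem 1,*

$$\lim_{\nu\to0}\ \sup_{t\le T}\ \inf_{\bar U\in\mathcal B}\int\eta(U^\nu(t)|\bar U)\,dm=0 .$$

*Proof.* Fix a small $\delta>0$ and a large integer $N$. Then choose small $\tau,h>0$. We let $\nu\to0$ first.

**Step 1: fronts and interactions.** We use a variant of front tracking [3]. A *configuration* is an ordered finite list of fronts with nondecreasing positions, separating constant states. It defines a step function $\bar U$. A front is one of the following:

- a shock or rarefaction of family 1 or 3, on the exact Lax curve, with signed strength $\varepsilon_i=[\bar u]$, negative for shocks;
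- a contact, with strength $\varepsilon_i=[\bar s]$;
- an *error front*, which is an arbitrary jump, with strength $\varepsilon_i=|[\bar U]|$.

Contacts and error fronts form family 2 and never move. Two fronts *approach* if the left one has the larger family. They also approach if both belong to family 1, or both to family 3, and at least one is a shock.

Choose a step function $\bar U_0$, equal to $U_*$ far out, with variation at most $C\delta_1$ and $\|\bar U_0-U_0\|_{L^2}\le\delta$. Resolve its jumps by Lax's Riemann solver, splitting rarefactions into pieces of strength at most $\delta$. These fronts have *generation* $g_i=1$.

Two adjacent approaching fronts $i,j$ at the same position *interact* as follows. If their families differ, swap them, keeping the strengths of the non-error fronts. If their families agree, merge them into a front of strength $\varepsilon_i+\varepsilon_j$. The merged front is regarded as the continuation of the one with lower generation. Fronts of zero strength are deleted.

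Since the wave curves are $C^2$, this leaves a mismatch $O(|\varepsilon_i\varepsilon_j|)$ with the outer states. We treat it by three rules.

- If one incoming front is an error front, it absorbs the mismatch.
- Otherwise, if $g_i+g_j\le N$, resolve the mismatch as above into new fronts of generation $g_i+g_j$.
- Otherwise, keep the mismatch as a new error front of generation $N$.

Put

$$b_i=2^{g_i}|\varepsilon_i|,\qquad V=\sum b_i,\qquad Q=\sum_{\rm approaching}b_ib_j.$$

An interaction gives $\Delta V\le Cb_ib_j$ and $\Delta Q\le-(1-CV)b_ib_j$. Glimm's argument [14] then shows that, for any order of interactions,

$$V\le C\delta_1,\qquad\sum_{\rm interactions}b_ib_j\le C\delta_1^2. \tag{5.1}$$

Thus $\bar U\in\mathcal B$. Rarefactions always have strength at most $\delta$.

Two given fronts interact at most once. A new non-error front is born from two fronts of lower generation, and an error front is born from two non-error fronts. By induction on the generation, the total numbers of fronts and interactions are bounded by some $n_*$ independent of $\tau,h,\nu$.

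The states depend only on the order of interactions. So only finitely many shocks can occur, and the constants $C'$ of Proposition 4.2 are uniform.

Between consecutive fronts define the weight

$$a=\exp\Lambda\Big(\sum_{\text{3-shocks on the left}}|\varepsilon_i|+\sum_{\text{1-shocks on the right}}|\varepsilon_i|-C\sum_{\text{past interactions}}|\varepsilon_i\varepsilon_j|\Big).$$

For $C$ large, an interaction does not increase $a$ outside the interacting pair. For $\delta_1$ small, $\frac12\le a\le2$. The weight jumps only at shocks, with the ratio required by Proposition 4.2.

Let $\phi_h$ be a smooth probability density supported in $[-h,h]$. We average over translates of the configuration:

$$F=\int\phi_h(\omega)\int a(m-\omega)\,\eta\big(U^\nu(t,m)\,\big|\,\bar U(m-\omega)\big)\,dm\,d\omega\ \ge0 .$$

Interactions do not increase $F$.

**Step 2: rearrangements at a fixed time.** A *forward move* shifts a 3-front to the right, or a 1-front to the left, without crossing another front. A forward move of length $\ell\le1$ increases the integral for each translate by at most $C\sqrt\ell$. Indeed, for a 3-shock, $H_y\ge-C$ gives $a_L\eta_L-a_R\eta_R\le C$. For a 3-rarefaction, $[\bar p],[\bar\theta]>0$, so

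$$\eta_L-\eta_R=[\bar u]u-[\bar p]v+[\bar\theta]s+\text{const}\le C(1+|u|+s_+)\le C(1+\sqrt{\eta_*}).$$

Now use (2.4), and reflection for 1-fronts.

A *rearrangement* has two stages. First, as long as some adjacent approaching pair has a gap at most $30n_*h$, close the gap by a forward move and let the pair interact.

Second, consider each maximal run of consecutive fronts with no adjacent approaching pair. It consists of 1-fronts, then 2-fronts, then 3-fronts. Move its $j$-th 3-front from the left, and its $j$-th 1-front from the right, forward by $10jh$, outermost first.

Afterwards all gaps are at least $10h$, except those between two 2-fronts, which play no role below.

**Step 3: flights.** Starting from a rearranged configuration, we advance time. In each translate, first move every 3-shock from $X+\omega$ to $X+h$, and every 1-shock to $X-h$. These are forward moves, and the shock positions no longer depend on $\omega$.

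Let each rarefaction travel with speed $[\bar p]/[\bar u]$. To each shock apply Proposition 4.2 in the box of length $h$ ahead of it. At its exit time, start a new box at the exit position. Process exits in chronological order, and measure gaps using the rear ends of the current boxes.

End the flight when a gap between adjacent approaching fronts is at most $7h$, or when the desired final time is reached. Gaps between non-approaching neighbours do not decrease. For two rarefactions of the same family, this holds because each speed lies between the characteristic speeds of its end states. Thus all relevant gaps stay at least $6h$, and each box is disjoint from the other boxes and translated fronts.

At the end, place each 3-shock at the point $X(t)$ of Proposition 4.2 and move it forward to $X(t)+h+\omega$. Treat 1-shocks symmetrically. We again have the translates of one configuration, and we rearrange it. Each flight except the last is followed by an interaction, so there are at most $n_*+1$ flights. All forward moves together cost at most $C(n_*)\sqrt h$.

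**Step 4: the change of $F$ during flights.** Outside the boxes use (2.2) and $d\ge0$. The fluxes at the ends of the boxes cancel those in $\mathcal E$.

*Shocks.* For small $\nu$, the gain $\tau|\varepsilon_i|h/2$ at an exit exceeds $2C'\nu$. So in one flight of duration $\Delta t$, a shock contributes at most $2\tau\Delta t+2C'\nu$, minus a fixed positive amount per exit.

Any other front, moving with speed $\lambda$, contributes the time integral of the $\phi_h$-average of

$$a\big([\mathcal F]-\lambda[\eta]\big),\qquad[\mathcal F]=[\bar u]\sigma-[\bar p]u+[\bar\theta]J+[\bar p\bar u].$$

*Contacts.* Only $a[\bar\theta]J$ remains, and it contributes $o(1)$ by Lemma 2.2.

*Rarefactions.* The terms in $\sigma+p$ and $J$ contribute $o(1)$. Since $\lambda=[\bar p]/[\bar u]$, the rest is $a$ times

$$[q]-\lambda[\eta]=-\varepsilon_i\Big(p+\lambda^2v-\lambda\frac{[\bar\theta]}{[\bar u]}s\Big)+\text{const}.$$

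This is independent of $u$. It is strictly concave in $(v,s)$, since $p=v^{-\gamma}e^{s/c_v}$ has positive definite Hessian. At the left state,

$$\lambda^2=-p_v+O(\varepsilon_i),\qquad \lambda[\bar\theta]/[\bar u]=p_s+O(\varepsilon_i).$$

So the global maximum is attained within $O(\varepsilon_i)$ of that state, where $q$ and $\eta$ are $O(\varepsilon_i^2)$. All rarefactions together contribute at most $CT\delta+o(1)$.

*Error fronts.* An error front stays at one position from its birth onward, and its weight is nonincreasing in time. When a front $j$ crosses it, both of its states are moved by a map that is $O(|\varepsilon_j|)$-close to the identity in $C^1$.

Consider the coefficients $a[\bar u]$, $a[\bar p]$, $a[\bar\theta]$ and $a[\bar p\bar u]$. By (5.1), their initial sizes and total variations in time, summed over all error fronts, are at most $C2^{-N}$. By Lemmas 2.1 and 2.2, the time primitives of the $\phi_h$-averages of $\sigma$, $u$ and $J$ are bounded by $C+o(1)$, with $C$ independent of $h$. Summation by parts over the whole time interval bounds the total contribution by $C2^{-N}+o(1)$.

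These estimates also hold if we stop after any finite number of exits. Since $F\ge0$ and each exit gains a fixed amount, there are only finitely many exits. The construction therefore reaches any given $t\le T$, and uniformly in $t$,

$$F(t)\le F(0)+C(\delta+2^{-N})+C(n_*)(\tau+\sqrt h)+o(1).$$

By (2.3), $F(0)\le C(\delta^2+h)+o(1)$. Let $\nu\to0$, then $\tau,h\to0$, and finally $\delta\to0$ and $N\to\infty$. ∎

## 6. Proof of Theorem 1

Proposition 5.1 gives compactness in space. It does not by itself allow passage to the limit, because the fluxes $p$ and $pu$ are not controlled by $\eta$. We use the truncation a second time.

**Step 1: the fluxes have no defect.** Let $\check U^\nu=U^\nu$ where $|U^\nu-U_*|\le\frac12$, and $\check U^\nu=U_*$ elsewhere. Fix $\hat U$ with $|\hat U-U_*|\le1/\Lambda$, and $\varphi\in C_c(\mathbb R)$. We claim that, uniformly in $0\le t_1\le t_2\le T$,

$$\int_{t_1}^{t_2}\!\!\int\varphi\,\big(\mathcal F(U^\nu|\hat U)-q(\check U^\nu|\hat U)\big)\,dm\,dt\to0. \tag{6.1}$$

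Apply Section 3 to $U^\nu(\nu t,\nu m)$ with $H=\Lambda\eta(\cdot|\hat U)$. Put $\Gamma^\nu(t,m)=\nu\Gamma(t/\nu,m/\nu)$ and $\mathcal S^\nu(t)=\{\Gamma^\nu(t,\cdot)>0\}$. By Proposition 5.1, the function

$$f^\nu=H(U^\nu)\,1_{\{|U^\nu-U_*|>\delta_0\}}$$

tends to zero in $L^\infty(0,T;L^1)$. Also $0\le H\le1+f^\nu$.

In the rescaled variables, Lemma 3.1(a) and $r\le z-\xi$ give

$$\Gamma(\xi)\le\int_\xi^{z+2r}(H-k/3)\,dm .$$

Hence $\Gamma^\nu\le\|f^\nu(t)\|_{L^1}$ and $\mathcal S^\nu\subset\{Mf^\nu\ge1\}$. So $\Gamma^\nu\to0$ uniformly, and the Lebesgue measure of $\mathcal S^\nu(t)$ tends to zero uniformly in $t$.

Let $D(t)=\int d\,dm$. Lemma 3.1(b),(d) give, almost everywhere,

$$\Lambda\mathcal F\,1_{\mathcal S^\nu}\le\partial_t\Gamma^\nu+C\big(1+\sqrt{\nu Md}+D(t)\big)1_{\mathcal S^\nu}.$$

Multiply by $\varphi\ge0$ and integrate. By (2.4) and (3.5), the right side tends to zero. Outside $\mathcal S^\nu$ we have $U^\nu=\check U^\nu$ and $|\mathcal F-q|\le C\sqrt{\nu d}$. This proves the upper bound in (6.1) for $\varphi\ge0$. Reflection gives the lower bound, and linearity gives (6.1).

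Now use the last expression in (2.2) with two values of $\hat u$, together with Lemma 2.2. For smooth $\varphi$, we obtain in the sense of (6.1)

$$\sigma+\check p^\nu\to0,\qquad\sigma u+\theta J+\check p^\nu\check u^\nu\to0.$$

Therefore, for $\varphi\in C_c^\infty(\mathbb R)$ and uniformly in $t_1,t_2$,

$$\Big[\int\varphi\,(v^\nu,u^\nu,E^\nu)\,dm\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\varphi'\,(-\check u^\nu,\check p^\nu,\check p^\nu\check u^\nu)\,dm\,dt+o(1). \tag{6.2}$$

**Step 2: identification of the limit.** The fluxes in (6.2) are bounded, so the conserved variables are asymptotically weakly equicontinuous in time. The set $\mathcal B$ is precompact in $L^2_{\rm loc}$. By Proposition 5.1, (2.3) and the Arzelà–Ascoli argument, every sequence $\nu\to0$ has a subsequence and a limit $U^\infty$ with

$$\sup_{t\le T}\int_K\eta(U^\nu|U^\infty)\,dm\to0\qquad\text{for every compact }K .$$

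The limit has datum $U_0$ and total variation at most $C_0\delta_1$ at each time. By (2.4), it tends to $U_*$ at infinity. By (6.2), it is a weak solution of the Euler system. By (2.1) and Lemma 2.2, it satisfies $s_t\ge0$.

The equations and the variation bound make $U^\infty$ Lipschitz in time with values in $U_*+L^1$. For small $\delta_1$, it therefore stays in the domain of the semigroup, and (B) gives $U^\infty=U$. Since the limit is unique, the whole family converges locally.

**Step 3: the tails.** Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[-\ell,\ell]$ and to $1$ outside $[-2\ell,2\ell]$, with $|\chi'|\le C/\ell$. We have $|q(\check U^\nu|U_*)|\le C\eta_*$. So (2.2), (2.4) and (6.1) give

$$\limsup_{\nu\to0}\ \sup_{t\le T}\int\chi\,\eta(U^\nu|U_*)\,dm\le C\int_{|m|>\ell}|U_0-U_*|^2\,dm+\frac C\ell .$$

The same bound holds for $U$ by Fatou's lemma. Using (2.3) and letting $\ell\to\infty$ completes the proof. ∎
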